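# Global controllability and reachable states of the focusing modified Korteweg–de Vries equation by the flatness approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing modified Korteweg–de Vries and Gardner equations on a bounded interval, with one Dirichlet control at the left endpoint. We prove that this nonlinear system is globally flat, and that every state in $L^2$ can be driven to rest in any positive time. We also determine exactly which states can be reached with smooth controls. This set depends neither on the initial state nor on the time, and it is described by holomorphic extension to a regular hexagon. No smallness is assumed. Along the way we prove the Gevrey $1/3$ smoothing effect conjectured by Martin, Rivas, Rosier and Rouchon.

## 1. Introduction

The Gardner equation
$$\partial_ty+\partial_x^3y+(a+by+cy^2)\,\partial_xy=0,\qquad a,b,c\in\mathbb R,\tag{1.1}$$
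is a standard model for long internal waves. It contains the linear Korteweg–de Vries (KdV) equation ($b=c=0$), the KdV equation ($c=0$) and the modified KdV equation ($b=0$). It is called *focusing* when $c>0$. We pose it for $x\in(-1,0)$, with
$$y(0,t)=\partial_xy(0,t)=0,\tag{1.2}$$
$$y(-1,t)=u(t),\qquad y(x,0)=y_0(x),\tag{1.3}$$
where $u$ is the only control.

This system smooths its data, so it cannot be exactly controllable in $L^2$. For KdV, Rosier [15] and Glass and Guerrero [6] proved local controllability to trajectories by Carleman estimates. Martin, Rivas, Rosier and Rouchon [12] treated the linear equation by flatness. They obtained null controls of Gevrey order $s\ge3/2$, and they reached all compatible states that are holomorphic in a large enough disc. Laurent, Rivas and Rosier [11] obtained a result of the latter kind for nonlinear equations with small data.

Much less is known for large data. The global result of Chapouly [1] for KdV uses additional controls, one of which acts in the equation. Small-time global null controllability fails for the viscous Burgers equation [7], and it was established only recently for the cubic heat equation [20]. The reachable set is known exactly for the linear heat equation on an interval [8].

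We answer two questions for every $c>0$.

1. (Global null controllability) Can an arbitrarily large $y_0$ be brought to rest in an arbitrarily short time?
2. (Reachable states) Exactly which states can be reached from $y_0$ in time $T$?

Solutions are real and are understood in the mild sense in $\mathcal B=C([0,T];L^2)\cap L^2(0,T;H^1)$; see Section 2.3. We write $g\in G^s$ if $|g^{(n)}|\le C^{n+1}n!^s$ on each compact set. The class $G^{s_1,s_2}$ has order $s_1$ in $x$ and $s_2$ in $t$.

**Theorem 1.1.** *Let $c>0$, $y_0\in L^2(-1,0)$, $T>0$ and $1<s<3$. There is a control $u\in G^s([0,T])$ such that the solution of (1.1)–(1.3) exists on $[0,T]$ and satisfies $y(\cdot,T)=0$.*

The answer to the second question requires three definitions. First, put $\rho=\sqrt3/2$ and
$$[x]=\rho^{-1}\max_{\nu^6=-1}\operatorname{Re}(\nu x),\qquad \mathcal H=\{x\in\mathbb C:[x]<1\}.$$
Thus $\mathcal H$ is the regular hexagon whose vertices are the sixth roots of unity. Let $\mathcal A^\infty$ be the space of functions holomorphic in $\mathcal H$ and smooth on $\overline{\mathcal H}$.

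Second, for $y_1\in C^\infty([-1,0])$, let $Y_n$ be the value of $\partial_t^ny$ computed from (1.1) at a time when $y=y_1$. We call $y_1$ *compatible* if $Y_n(0)=Y_n'(0)=0$ for all $n\ge0$.

Third, write $(g*h)(\xi)=\int_0^\xi g(\xi-\eta)h(\eta)\,d\eta$. For $q\in C([0,1])$, and for $x,\xi\ge0$ with $x+\xi\le1$, set
$$R_0(x,\xi)=q(x+\xi),\qquad R_n(x,\xi)=\sum_{i+j=n-1}\int_0^\xi q(x+\eta)\,(R_i*R_j)(x+\eta,\xi-\eta)\,d\eta,$$
where the convolution acts in the second variable. Define $\Phi(q)=\sum_{n\ge0}R_n(0,\cdot)$. This series converges for every $q$. Finally, let
$$\mathcal R=\Big\{y_1\in C^\infty([-1,0];\mathbb R)\text{ compatible}:\ \Phi\Big(\sqrt{\tfrac c6}\,\big(y_1(-\,\cdot)+\tfrac b{2c}\big)\Big)\text{ extends to a function in }\mathcal A^\infty\Big\}.$$

**Theorem 1.2.** *Let $c>0$, $y_0\in L^2(-1,0)$ and $T>0$. A function $y_1$ is the final state $y(\cdot,T)$ of a solution of (1.1)–(1.3) with $u\in C^\infty([0,T])$ if and only if $y_1\in\mathcal R$.*

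**Corollary 1.1.** *Let $c>0$.*

1. *The final state of any solution with a smooth control can be reached from every $y_0\in L^2(-1,0)$ in every positive time.*
2. *The set $\mathcal R$ is dense in $L^2(-1,0)$.*
3. *Every real compatible state that extends to a function in $\mathcal A^\infty$ belongs to $\mathcal R$, whatever its size. Every element of $\mathcal R$ extends meromorphically to $\mathcal H$.*

**Remark 1.1.**

1. The sign of $c$ matters. If $c<0$ and $y_0=0$, multiply (1.1) by $(x+1)^6y$ and integrate. The quartic term absorbs the quadratic and cubic ones, so $\int(x+1)^6y(x,T)^2dx\le CT$ for every control. The reachable set is then not dense.
2. The controllability proofs use complete integrability and the focusing sign. They do not cover $c=0$, $b\ne0$. They do apply to the linear equation, with $\Phi$ replaced by the identity.

Theorem 1.2 rests on an exact parameterization of the system. A *trajectory* on an open interval $I$ is a real solution $y\in C^\infty([-1,0]\times I)$ of (1.1)–(1.2). Its *flat output* is $z=\partial_x^2y(0,\cdot)$. Let $\mathcal Z(I)$ be the set of real functions that, near each point of $I$, have the form $\int e^{i\tau t}g(\tau)\,d\tau$ with
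$$\int|g(\tau)|\,e^{\rho|\tau|^{1/3}}(1+|\tau|)^p\,d\tau<\infty\quad\text{for all }p.$$
This is an algebra, and it contains $G^s(I)$ for $s<3$.

**Theorem 1.3.** *Let $c>0$. The map $y\mapsto z$ is a bijection from the set of trajectories on $I$ onto $\mathcal Z(I)$. The state $y(\cdot,t)$ depends only on the sequence $(z^{(n)}(t))_{n\ge0}$.*

The range $s>1$ in Theorem 1.1 comes from the next result. Its last assertion is the conjecture in [12, Section 2.2], where the regularity $G^{1/2,3/2}$ was proved.

**Theorem 1.4.** *Let $a,b,c\in\mathbb R$. Every solution $y\in\mathcal B$ of (1.1)–(1.3) with $u=0$ is real analytic on $[-1,0]\times(0,T)$. If $b=c=0$ and $a\ge0$, then $y\in G^{1/3,1}([-1,0]\times[\varepsilon,T])$ for $0<\varepsilon<T$.*

Several ideas come from earlier work. Cutting off the flat output of the free solution is the method of [12]. The transform $\Phi$ is the analogue of Simon's $A$-function [18] for a skew-selfadjoint Dirac system. The inverse problem for that system and the evolution of its Weyl function are known [5, 16]; we prove the versions we need. The closest precedent for our continuation in $x$ is due to Domrin. He showed that local holomorphic solutions of soliton equations are meromorphic in $x$ [2], and that real analytic solutions of the focusing Schrödinger equation extend to whole strips [3]. Control requires going beyond analytic data, because analytic functions cannot be cut off.

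Section 2 constructs trajectories from flat outputs and proves Theorems 1.4 and 1.1. Section 3 proves Theorems 1.3 and 1.2. The appendix contains the basic well-posedness and regularity facts.

## 2. Global null controllability by the flatness approach

Except in Section 2.3 and the appendix, we assume $c>0$. Multiplying $y$ by a constant, we may take $c=6$. Primes on functions of $x$ denote $\partial_x$.

### 2.1. A change of unknown

Put $q_*=b/12$, $\alpha=a-6q_*^2$ and $q(x,t)=y(-x,t)+q_*$. Then (1.1)–(1.2) become, for $x\in[0,1]$,
$$\partial_tq=K(q):=q'''+(6q^2+\alpha)q',\qquad q(0,t)=q_*,\quad q'(0,t)=0.\tag{2.1}$$

By induction on $n$,
$$R_n(x,\xi)=\xi^{2n}\int_{[0,1]^{2n+1}}\prod_{i=0}^{2n}q(x+\sigma_i\xi)\,d\mu_n(\sigma),\tag{2.2}$$
where $\mu_n$ is a positive measure independent of $q$. Taking $q=1$ gives the Catalan recursion, so $\mu_n$ has mass $1/(n!(n+1)!)$. Hence $\Phi$ is an entire map on each $C^k([0,1])$, it preserves $\mathcal A^\infty$, and $D\Phi(0)=\mathrm{Id}$. For $A=\Phi(q)$ we have
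$$A(0)=q(0),\qquad A'(0)=q'(0),\qquad A''(0)=q''(0)+q(0)^3.\tag{2.3}$$

For real $A\in C([0,1])$ and $x\in[0,1]$, define a compact operator on $C([0,1])$ by
$$(\Gamma_xk)(\xi)=x\int_{1-\xi}^1A\big(x(\xi+\eta-1)\big)k(\eta)\,d\eta.$$
Its kernel is real and symmetric. Therefore $\mathrm{Id}+\Gamma_x^2$ is injective, and hence invertible, whatever the size of $A$. This is where the focusing sign enters. Set
$$\Psi(A)(x)=\big((\mathrm{Id}+\Gamma_x^2)^{-1}A(x\,\cdot)\big)(1).\tag{2.4}$$
Also put $\mu_*=q_*^3+\alpha q_*$ and
$$\mathcal F(A)=q_*\,(A'-A'(0))*(A'-A'(0))+(A''(0)+\mu_*)\,A*A.$$

**Proposition 2.1.** *For each $k$, the map $\Phi$ is a real analytic diffeomorphism of $C^k([0,1];\mathbb R)$ with inverse $\Psi$. A function $y$ is a trajectory if and only if $A(\cdot,t)=\Phi(q(\cdot,t))$ is a smooth real solution of*
$$\partial_tA=A'''+\alpha A'-\mathcal F(A),\tag{2.5}$$
$$A(0,t)=q_*,\qquad A'(0,t)=0.\tag{2.6}$$
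*In that case $z=A''(0,\cdot)-q_*^3$.*

*Proof. Step 1: the Riccati equation.* Let $q$ be smooth, and extend it to a smooth function with compact support in $[0,\infty)$. By (2.2), $R=\sum R_n$ and its derivatives grow at most exponentially in $\xi$, and $R$ vanishes for large $x$. The recursion gives
$$\partial_xR=\partial_\xi R-q\,R*R,\qquad R(x,0)=q(x).$$
So $r(x,\lambda)=\int_0^\infty e^{-\lambda\xi}R(x,\xi)\,d\xi$ is bounded for large $\operatorname{Re}\lambda$ and solves
$$r'=\lambda r-q(1+r^2).\tag{2.7}$$

*Step 2: inversion.* Let $k_1,k_2$ solve the linear Volterra system, for $0\le\xi\le x$,
$$k_1(x,\xi)=\int_\xi^xq(\eta)k_2(\eta,\eta-\xi)\,d\eta,\qquad k_2(x,\xi)=-q(\xi)-\int_\xi^xq(\eta)k_1(\eta,\eta-\xi)\,d\eta.$$
Write $(Jk)(\xi)=k(x-\xi)$ and $\widehat k=\int_0^xe^{-\lambda\xi}k\,d\xi$. The matrix
$$N=\begin{pmatrix}1+\widehat{k_1}&\widehat{k_2}\\-\widehat{Jk_2}&e^{-\lambda x}+\widehat{Jk_1}\end{pmatrix}\quad\text{satisfies}\quad N'=\begin{pmatrix}0&-q\\q&-\lambda\end{pmatrix}N,\quad N(0)=\mathrm{Id}.$$
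For the first row this follows by differentiation. For the second row, use $N_{21}(\lambda)=-e^{-\lambda x}N_{12}(-\lambda)$ and $N_{22}(\lambda)=e^{-\lambda x}N_{11}(-\lambda)$.

By (2.7), the vector $\exp(-\lambda x+\int_0^xqr)\,(r,1)^\top$ solves the same system. Hence
$$N(x)\,(r(0,\lambda),1)^\top=O(e^{-x\operatorname{Re}\lambda})$$
in a right half-plane. Since $r(0,\cdot)$ is the Laplace transform of $A=\Phi(q)$, the Paley–Wiener theorem gives
$$k_2+A+A*k_1=0,\qquad Jk_1=A*Jk_2\qquad\text{on }[0,x].$$
After rescaling $[0,x]$ to $[0,1]$, the operator $k\mapsto A*Jk$ becomes $\Gamma_x$. Thus $(\mathrm{Id}+\Gamma_x^2)k_2=-A(x\,\cdot)$. As $k_2(x,x)=-q(x)$, we obtain $\Psi(\Phi(q))=q$.

The map $\Psi$ is real analytic on $C^k$. Indeed, $A\mapsto(x\mapsto\Gamma_x)$ is bounded and linear into the Banach algebra $C^k([0,1];\mathcal L(C([0,1])))$, in which inversion is analytic. By density, $\Psi\circ\Phi=\mathrm{Id}$ on $C^k$. Since $D\Phi(0)=\mathrm{Id}$, we have $\Phi\circ\Psi=\mathrm{Id}$ near $0$, and then everywhere by analytic continuation.

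*Step 3: the evolution.* Let $\dot r$ be the derivative of $r$ with respect to $q$ in the direction $K(q)$. It vanishes for large $x$ and solves
$$\dot r'=(\lambda-2qr)\dot r-K(q)(1+r^2).$$
Substitution, using (2.7), shows that
$$\lambda(\lambda^2+2q^2+\alpha)r-(\lambda^2q+q''+2q^3+\alpha q)(1+r^2)-\lambda q'(1-r^2)$$
has the same two properties. It therefore equals $\dot r$.

Suppose that $q(0)=q_*$ and $q'(0)=0$, and evaluate at $x=0$. Modulo polynomials in $\lambda$, the functions $\lambda^kr$ and $\lambda^2r^2$ are the Laplace transforms of $A^{(k)}$ and $2q_*A'+A'*A'$. The polynomial parts must cancel, since Laplace transforms tend to $0$ as $\lambda\to+\infty$. With (2.3), this gives
$$D\Phi(q)K(q)=A'''+\alpha A'-\mathcal F(A).$$
Since $D\Phi(q)$ is injective, (2.1) is equivalent to (2.5)–(2.6). ∎

### 2.2. Flatness property

The nonlinearity in (2.5) is of Volterra type. As a result, it cannot cause blow-up in $x$.

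**Proposition 2.2.** *Let $z\in\mathcal Z(I)$. There is exactly one trajectory $y$ on $I$ with flat output $z$. The associated function $A$ extends smoothly to $\overline{\mathcal H}\times I$ and is holomorphic in $x$. The state $y(\cdot,t)$ depends only on the derivatives of $z$ at $t$. If $z\in G^s(I)$ with $1<s<3$, then $y(-1,\cdot)\in G^s(I)$.*

*Proof.* Let $M(\tau)=(1+|\tau|)^p$. For $\theta\ge0$, the functions $g(t)=\int e^{i\tau t}dm(\tau)$ with
$$\|g\|_\theta=\int e^{\theta|\tau|^{1/3}}M(\tau)\,d|m|(\tau)<\infty$$
form a Banach algebra $\mathcal W_\theta$. Replace $z$ by a real local representative, so that $Z=z+q_*^3\in\mathcal W_\rho$ for every $p$.

Take $B=A''$ as the unknown, with $A'=1*B$ and $A=q_*+1*1*B$. Then (2.5)–(2.6) and $A''(0,\cdot)=Z$ follow from
$$B(x)=E(x)Z+\int_0^xE(x-\xi)G(\xi)\,d\xi,\qquad G=-\alpha A'+q_*A'*A'+(Z+\mu_*)A*A.\tag{2.8}$$
Here $E(x)$ is the Fourier multiplier with symbol $\frac13\sum_{\sigma^3=i\tau}e^{\sigma x}$, and integrals are taken along segments. The symbol is bounded by $e^{\rho[x]|\tau|^{1/3}}$. So for $\xi\in[0,x]$, the operator $E(x-\xi)$ has norm at most one from $\mathcal W_{\rho(1-[\xi])}$ to $\mathcal W_{\rho(1-[x])}$.

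Consider the Banach space of holomorphic maps $B:\mathcal H\to\mathcal W_0$ with
$$\|B\|=\sup_{x\in\mathcal H}e^{-L|x|}\|B(x)\|_{\rho(1-[x])}<\infty.$$
In this space $\|g*h\|\le\|g\|\|h\|$, and the integral in (2.8) has norm at most $\|G\|/L$. For large $L$, the right side of (2.8) is therefore a contraction of the ball of radius $\|Z\|_\rho+1$. The same estimate gives uniqueness in the whole space. Hence the fixed point is independent of $p$, and it is real for real $x$.

All time derivatives of $A,A',A''$ are bounded. By (2.5), so are all other derivatives, and $A$ is smooth up to $\partial\mathcal H$. Equation (2.5) also expresses the Taylor coefficients of $A(\cdot,t)$ at $x=0$ as polynomials in the $z^{(n)}(t)$. Thus $A(\cdot,t)$ depends only on these numbers, and the solutions built from different local representatives agree. Proposition 2.1 turns $A$ into a trajectory.

If $z\in G^s$, repeat the argument with $M(\tau)=e^{\varepsilon|\tau|^{1/s}}$ for small $\varepsilon$. Then $t\mapsto A(\cdot,t)\in C([0,1])$ is of class $G^s$. Composition with the analytic map $\Psi$ preserves this class.

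For uniqueness, extend the difference $w$ of two trajectories with the same flat output by zero to $x>0$. It belongs locally to $L^2_tH^3_x$ and solves $\partial_tw+w'''+r_1w'+r_0w=0$ with locally bounded coefficients. By the theorem of Saut and Scheurer [17], such a solution on a rectangle is zero if it vanishes on a vertical substrip. ∎

### 2.3. Smoothing effect

Here $a,b,c$ are arbitrary. Put $f(y)=ay+by^2/2+cy^3/3$, and consider
$$\partial_tw+w'''+F'=0,\qquad w(-1,t)=w(0,t)=w'(0,t)=0.\tag{2.9}$$
For smooth $u$, we say that $y\in\mathcal B$ solves (1.1)–(1.3) if $y(\cdot,0)=y_0$ and $w=y-x^2u$ is a mild solution of (2.9) with $F=f(y)+\frac13x^3\partial_tu$.

We use T. Kato's exponential weights [10], with an exponent that grows with the number of derivatives. We also use K. Kato's device of taking powers of a single cutoff [9]. For $\beta\ge1$, let $|g|_\beta$ and $\|g\|_\beta$ be the norms of $e^{\beta(x+1)}g$ in $L^2_x$ and $L^2_{x,t}$.

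**Lemma 2.1.** *(i) Let $\chi\in C_c^\infty(0,T)$ with $0\le\chi\le1$, and let $1\le m\le3\beta^3$. If $w\in\mathcal B$ solves (2.9) with $F\in L^1_tH^1_x\cap L^2_{x,t}$, then*
$$\|\chi^mw'\|_\beta\le C_\chi\big(\beta\|\chi^{m-1}w\|_\beta+\beta^{-1}\|\chi^mF\|_\beta\big).\tag{2.10}$$
*(ii) If $w=g'''+F'$ on $(-1,0)$ and $0<\ell\le1/\beta$, then*
$$|w|_\beta\le C\big(\ell|w'|_\beta+\ell^{-2}|g'|_\beta+\ell^{-1}|F|_\beta\big).\tag{2.11}$$

*Proof.* (i) Multiply (2.9) by $\chi^{2m}e^{2\beta(x+1)}w$ and integrate; this is justified by density. After dropping a nonnegative boundary term, we get
$$3\beta\|\chi^mw'\|_\beta^2\le(4\beta^3+Cm)\|\chi^{m-1}w\|_\beta^2+\|\chi^mF\|_\beta\big(\|\chi^mw'\|_\beta+2\beta\|\chi^mw\|_\beta\big).$$
This gives (2.10).

(ii) Divide $(-1,0)$ into intervals with lengths between $\ell/2$ and $\ell$. On each of them the weight is comparable to a constant. Compare $w$ with its average against a smooth bump by Poincaré's inequality, and integrate by parts in that average. ∎

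The next lemma is proved in the appendix.

**Lemma 2.2.** *Let $y_0\in L^2$ and let $u$ be smooth. A solution exists for a short time. A solution in $\mathcal B$ is unique, and it is smooth on $[-1,0]\times(0,T)$.*

*Proof of Theorem 1.4.* Fix $\chi$ as in Lemma 2.1. Put $y_n=\partial_t^ny$, $f_n=\partial_t^nf(y)$ and $\beta_n=n^{1/3}$. For $n\ge2$ define
$$d_n=\|\chi^{3n-3}y_n'\|_{\beta_n}+\beta_n\|\chi^{3n-4}y_n\|_{\beta_n},\qquad F_n=\|\chi^{3n-3}f_n\|_{\beta_n}.$$
Apply (2.10) to $y_n$. Apply (2.11) to $y_n=-y_{n-1}'''-f_{n-1}'$, with $\ell=\varepsilon\chi(t)/\beta_n$ and $\varepsilon$ small and fixed. Since $\beta_n\le\beta_{n-1}+1$, absorbing the term containing $\varepsilon y_n'$ gives
$$d_n\le C\big(nd_{n-1}+n^{2/3}F_{n-1}+n^{-1/3}F_n\big),\qquad n\ge3.\tag{2.12}$$

We claim that $d_n\le L^{n-1}n!/n^3$ for some $L\ge1$ and all $n\ge2$. Suppose this holds for all indices below some $n\ge7$. The constants below do not depend on $L$ or $n$.

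The function $\chi^{3k}e^{\beta_k(x+1)}y_k$ vanishes at $x=0$ and has compact support in time. For $k\ge2$, its mixed derivative $\partial_t\partial_x$ has $L^2$ norm at most $C(d_{k+1}+kd_k)$. Hence
$$\sup\chi^{3k}e^{\beta_k(x+1)}|y_k|\le CL^k\frac{k!}{(k+1)^2},\qquad0\le k\le n-2,\tag{2.13}$$
where the cases $k=0,1$ follow from smoothness.

Let $m\in\{n-1,n\}$. By Leibniz's rule, $f_m-f'(y)y_m$ is a sum, with bounded coefficients, of terms
$$\frac{m!}{j!\,k!\,l!}\,y_jy_ky_l,\qquad j+k+l=m,\quad j\le k\le l<m,$$
and of similar terms with two factors. We have $l\ge m/3$ and $\beta_m\le\beta_j+\beta_k+\beta_l$. Use (2.13) for $y_j$ and $y_k$, and the induction hypothesis for $y_l$. This gives $F_m\le Cd_m+CL^{m-1}m!/m^3$. Then (2.12) yields
$$d_n\le Cn^{-1/3}d_n+C\big(L^{-1}+n^{-1/3}\big)L^{n-1}n!/n^3.$$
The induction closes when $n\ge n_0$ and $L$ is large, with $n_0$ independent of $L$. Increasing $L$ covers $2\le n<n_0$. The claim follows.

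Thus $t\mapsto y(\cdot,t)$ is analytic with values in $H^1$, and by the equation with values in every $H^k$. Write (1.1) as a first-order system in $x$. At any point, the Cauchy–Kovalevskaya theorem provides a jointly analytic solution with the Cauchy data of $y$. That solution is unique among those that are $C^1$ in $x$ and holomorphic in $t$ [13]. Hence $y$ is jointly analytic.

In the linear case the solution is global, and $P^iy=(-1)^i\partial_t^iy$ with $P=\partial_x^3+a\partial_x$. By [12, Lemma 2.2],
$$\|g\|_{W^{3n,\infty}}\le C^n\sum_{i\le n}\|P^ig\|_\infty.$$
So $|\partial_x^l\partial_t^my|\le C^{n+m+1}n!\,m!$ on $[-1,0]\times[\varepsilon,T]$ for $l\le3n$. This is the regularity $G^{1/3,1}$. ∎

### 2.4. Proof of Theorem 1.1

Let $\bar y$ be the solution with $u=0$, defined on $[0,T_0]$ for some $T_0\le T/2$. By Theorem 1.4, its flat output $\bar z$ is analytic on $(0,T_0)$. Choose $\chi_0\in G^s(\mathbb R)$ equal to $1$ for $t\le T_0/3$ and to $0$ for $t\ge2T_0/3$.

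Let $y$ be the trajectory on $(0,\infty)$ with flat output $\chi_0\bar z$, given by Proposition 2.2. By uniqueness, $y=\bar y$ for $t<T_0/3$ and $y=0$ for $t>2T_0/3$. Hence $y\in\mathcal B$, $y(\cdot,0)=y_0$ and $y(\cdot,T)=0$. The control $u=y(-1,\cdot)$ vanishes near $t=0$ and belongs to $G^s([0,T])$. ∎

## 3. Reachable states

### 3.1. The exact class of flat outputs

**Proposition 3.1.** *Let $A$ be a smooth solution of (2.5) in one of the following situations:*

*(a) $A$ is defined on $[0,1]\times I$ and satisfies (2.6);*

*(b) $A$ is defined on $\overline{\mathcal H}\times I$ and is holomorphic in $x$.*

*Then the real and imaginary parts of $Z=A''(0,\cdot)$ belong to $\mathcal Z(I)$.*

Case (a), together with Propositions 2.1 and 2.2, proves Theorem 1.3. The proof uses truncated exponential weights, a familiar tool in the study of decay of solitary waves (see for example [4]).

*Proof. Step 1: localization.* In case (a) let $\Sigma=[0,1]$. In case (b) let $\Sigma$ be the union of the three legs $[0,\omega]$, $\omega^3=1$. Fix $t_0$ in the interior of a compact interval $J\subset I$. After multiplying by a cutoff, we may assume that $A$ has compact support in time and satisfies the hypotheses for $t\in J$.

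Choose a Lipschitz function $\phi:\mathbb R\to[0,\rho]$ that vanishes near $t_0$ and equals $\rho$ outside $J$. Put
$$\theta(x,t)=\rho(1-|x|)-\phi(t),\qquad\theta_+=\max(\theta,0),\qquad\langle g\rangle_\kappa=\sup_{\Sigma\times\mathbb R}e^{\kappa\theta_+}|g|,$$
$$V=(A,A',xZ),\qquad G=A'''-\partial_tA.$$

Take $\varphi\ge0$ in $G^{3/2}$, supported in $[-1,1]$, whose integer translates sum to one. Set $\varphi_j(\tau)=\varphi(|\tau|^{1/3}-j)$ for $j\ge2$, and $\varphi_1=1-\sum_{j\ge2}\varphi_j$. Let $\Delta_j$ be the Fourier multiplier in time with symbol $\varphi_j$.

Let $j\ge j_0$, with $j_0$ large, and let $0\le\kappa\le j$. Put $\tilde\varphi_j=\varphi_{j-1}+\varphi_j+\varphi_{j+1}$. Suppose that a symbol $h$ is holomorphic and bounded by one within distance $j^2$ of $\operatorname{supp}\tilde\varphi_j$. Rescaling $\tau$ by $j^2$ shows that the kernels of $h\varphi_j$ and $h\tilde\varphi_j$ are bounded by
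$$Cj^2\exp\big(-\gamma(j^2|t|)^{2/3}\big)\quad\text{for some }\gamma>0.$$
Over a time difference $t$, both $\kappa\theta$ and $\kappa\theta_+$ vary by at most $Cj\min(|t|,1)\le Cj|t|^{2/3}$. So, at fixed $x$, these multipliers are uniformly bounded on $L^\infty_t$ with either weight $e^{\kappa\theta}$ or $e^{\kappa\theta_+}$.

We write $\varepsilon_j$ for any quantity that is $O(j^{-p})$ for all $p$, uniformly in $\kappa$. If $g$ is bounded with all its time derivatives and vanishes for $t\in J$, then
$$\langle\Delta_jg\rangle_\kappa=\varepsilon_j.\tag{3.1}$$
To see this, apply the multiplier $(i\tau)^{-p}\varphi_j$ to $\partial_t^pg$, which is supported where $\theta_+=0$.

*Step 2: the linear estimate.* We show that
$$j\langle\Delta_jV\rangle_\kappa+\sup_te^{\kappa\theta_+(0,t)}|\Delta_jZ|\le C\langle\Delta_jG\rangle_\kappa+\varepsilon_j.\tag{3.2}$$
Since $e^{\kappa\theta_+}\le1+e^{\kappa\theta}$ and $A$ is smooth, it suffices to bound the left side with the weight $e^{\kappa\theta}$.

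For $\omega^3=1$, let $\sigma_\omega$ be the multiplier $\bar\omega(i\tau)^{1/3}$, with the principal root. Put
$$W_\omega=(\partial_x^2+\sigma_\omega\partial_x+\sigma_\omega^2)\Delta_jA,\qquad\text{so that}\qquad(\partial_x-\sigma_\omega)W_\omega=\Delta_jG.$$
In the complex neighbourhood of Step 1, we have $\operatorname{Re}(\sigma_\omega\omega)=\rho j+O(1)$. For the other two cube roots $\omega'$, we have $\operatorname{Re}(\sigma_\omega\omega')\le C$.

On the leg $[0,\omega]$, integrate from the outer end:
$$W_\omega(x)=e^{\sigma_\omega(x-\omega)}W_\omega(\omega)-\int_x^\omega e^{\sigma_\omega(x-\xi)}\Delta_jG(\xi)\,d\xi.$$
Since $\theta(\omega,t)\le0$, the first term contributes $\varepsilon_j$. After weighting, the kernel in the second term is bounded by $Ce^{-\rho(j-\kappa)|x-\xi|}$. Hence
$$e^{\kappa\theta}|W_\omega|\le\frac C{1+j-\kappa}\langle\Delta_jG\rangle_\kappa+\varepsilon_j\quad\text{on }[0,\omega].\tag{3.3}$$

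In particular, (3.3) holds at $x=0$ for all three roots $\omega$. In case (b) this is immediate. In case (a), (2.6) and (3.1) show that the three functions $W_\omega(0)$ differ by $\varepsilon_j$ in the weighted norm.

On any other leg, integrate from $0$. This gives $e^{\kappa\theta}|W_\omega|\le C\langle\Delta_jG\rangle_\kappa+\varepsilon_j$ on all of $\Sigma$. Now
$$3\Delta_jA=\sum\sigma_\omega^{-2}W_\omega,\qquad3\Delta_jA'=\sum\sigma_\omega^{-1}W_\omega,\qquad3\Delta_jZ=\sum W_\omega(0).$$
This proves (3.2) for $A$, $A'$ and $Z$. For $xZ$, combine (3.3) at $x=0$ with $|x|e^{-\kappa\rho|x|}\le C/(1+\kappa)$ and $(1+\kappa)(1+j-\kappa)\ge j$.

*Step 3: the nonlinear terms.* Fix $p\ge3$ and a truncation level $N\ge1$. For $0\le\eta\le1$, put
$$\kappa_j=\eta\min(j,N),\qquad e_j(\eta)=\langle\Delta_jV\rangle_{\kappa_j},\qquad S(\eta)=\sup_{j\ge1}j^pe_j(\eta).$$
Then $S(\eta)\le e^{\eta N}S(0)<\infty$.

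Up to an error covered by (3.1), $G=\mathcal F(A)-\alpha A'$. At a point $x$, this is a finite sum of averages of products of at most three components $V(\xi,t)$, with $\xi\in[0,x]$. The coefficients are bounded and independent of $t$. For example,
$$Z\,(A*A)(x)=xZ\int_0^1A(\sigma x)A((1-\sigma)x)\,d\sigma.$$
At all these points $\theta_+(\xi,t)\ge\theta_+(x,t)$.

Expand the factors into blocks with indices $k\ge l\ge m$, counting a missing factor as the constant $1$ with index $1$. Comparing frequency supports, and using
$$(X^3+Y^3+U^3)^{1/3}\le X+\tfrac13(Y+U)\qquad(X\ge Y\ge U\ge0),$$
we see that $\Delta_j$ annihilates the product unless
$$j\le k+\tfrac13(l+m)+3\qquad\text{and}\qquad|j-k|\le l+m+4.$$
In that case $j\le5k$ and $\kappa_j\le\kappa_k+\frac13(\kappa_l+\kappa_m)+3$. The product therefore contributes at most $Ce_k(\eta)e_l(\eta/3)e_m(\eta/3)$. For given $j,l,m$, there are at most $Clm$ admissible values of $k$. Summing, we obtain
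$$j^p\langle\Delta_jG\rangle_{\kappa_j}\le C+C\big(1+S(\eta/3)\big)^2S(\eta).\tag{3.4}$$

*Step 4: conclusion.* Let $j_1\ge j_0$. Use (3.2) and (3.4) for $j\ge j_1$, and the trivial bound for $j<j_1$. This gives
$$S(\eta)\le C_0e^{\eta j_1}+\frac{C_0}{j_1}\big(1+S(\eta/3)\big)^2S(\eta),\tag{3.5}$$
where $C_0\ge S(0)$ is independent of $N$, $\eta$ and $j_1$.

Choose $j_1\ge2C_0(1+4C_0)^2$ and put $\eta_0=(\log2)/j_1$. For $\eta\le\eta_0$, (3.5) shows that $S(\eta/3)\le4C_0$ implies $S(\eta)\le4C_0$. This bound holds for $\eta\le1/N$, and hence for all $\eta\le\eta_0$. Finitely many further applications of (3.5), with larger values of $j_1$, bound $S(1)$ independently of $N$.

Letting $N\to\infty$ in (3.2) and (3.4), we get
$$|\Delta_jZ(t)|\le C_pj^{-p}e^{-\rho j}\qquad\text{wherever }\phi(t)=0.$$
Let $\chi\in G^{3/2}$ be supported in this set and equal to one near $t_0$. We estimate the Fourier transform of $\chi Z=\sum\chi\Delta_jZ$ at $|\tau|=v^3$, for large $v$. The terms with $j\ge v-2$ contribute $O(v^{-p}e^{-\rho v})$. The sum of the other blocks $\Delta_jZ$ has its spectrum at distance at least $v^2$ from $\tau$, so it contributes $O(e^{-\gamma v^{4/3}})$. As $p$ is arbitrary, the proposition follows. ∎

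### 3.2. The Cauchy problem on the hexagon

The following result plays the role that the Gevrey version of Borel's theorem plays in [12]. It involves no loss in the size of the domain.

**Proposition 3.2.** *For every $A_1\in\mathcal A^\infty$ there are $\delta>0$ and a smooth solution $A$ of (2.5) on $\overline{\mathcal H}\times(-\delta,\delta)$, holomorphic in $x$, with $A(\cdot,0)=A_1$.*

*Proof.* For nonintegral $\ell>2$, let $\mathcal A^\ell$ be the space of holomorphic functions in the Hölder class $C^\ell(\overline{\mathcal H})$. Its norm is denoted by $\|\cdot\|_\ell$.

*Step 1: the linear equation, with a loss of one derivative.* For $\nu^6=-1$, put
$$\lambda_\nu(r)=r\nu-\frac\alpha{3r\nu}\quad(r\ge1),\qquad\lambda_\nu(r)=r\lambda_\nu(1)\quad(0\le r\le1).$$
Both $\lambda_\nu-r\nu$ and $d\lambda_\nu/dr$ are bounded. For $r\ge1$, the number
$$\lambda_\nu^3+\alpha\lambda_\nu=(r\nu)^3-\alpha^3(3r\nu)^{-3}$$
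is purely imaginary.

Let $g\mapsto\tilde g$ be Stein's extension operator [19] followed by a fixed cutoff. It maps $C^\ell(\overline{\mathcal H})$ boundedly into $C^\ell(\mathbb C)$ for every $\ell$. For $g\in\mathcal A^{\ell+1}$, the function $\bar\partial\tilde g$ vanishes on $\mathcal H$, and outside $\mathcal H$ it satisfies
$$|\bar\partial\tilde g(\zeta)|\le C\|g\|_{\ell+1}([\zeta]-1)^\ell.$$
Divide the exterior of $\mathcal H$ into the six sets $D_\nu$ on which $\operatorname{Re}(\nu\zeta)=\rho[\zeta]$. For $\zeta\in D_\nu$ and $x\in\mathcal H$,
$$\frac1{\zeta-x}=\int_0^\infty e^{-\lambda_\nu(r)(\zeta-x)}\,d\lambda_\nu(r).$$
The Cauchy–Pompeiu formula then gives $g(x)=\sum_\nu\int_0^\infty e^{\lambda_\nu x}h_\nu\,d\lambda_\nu$, where
$$h_\nu(r)=-\frac1\pi\iint_{D_\nu}e^{-\lambda_\nu(r)\zeta}\,\bar\partial\tilde g(\zeta),\qquad|h_\nu(r)|\le C\|g\|_{\ell+1}\frac{e^{-\rho r}}{(1+r)^{\ell+1}}.$$

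For $|t|\le1$ define
$$U(t)g=\sum_\nu\int_0^\infty e^{\lambda_\nu x+(\lambda_\nu^3+\alpha\lambda_\nu)t}\,h_\nu\,d\lambda_\nu.$$
The part of this integral with $2^n\le r<2^{n+1}$ has $k$-th derivative $O(2^{n(k-\ell)}\|g\|_{\ell+1})$ on $\overline{\mathcal H}$. Hence
$$\|U(t)g\|_\ell\le C\|g\|_{\ell+1}.\tag{3.6}$$
Moreover $U(0)g=g$. For $g\in\mathcal A^\infty$, the function $U(t)g$ is a smooth solution of $\partial_tA=A'''+\alpha A'$.

*Step 2: the nonlinearity gains one derivative.* Put $g_1=1*g$ and $g_2=1*g_1$. Two integrations by parts in $\frac12(g*g)(x)=\int_0^{x/2}g(x-\xi)g(\xi)\,d\xi$ give
$$\tfrac12(g*g)(x)=g(0)g_1(x)+g'(0)g_2(x)-(g_1g+g_2g')(x/2)+\int_0^{x/2}g_2(x-\xi)g''(\xi)\,d\xi.$$
Apply this with $g=A$, and with $g=A'-A'(0)$, for which the first term vanishes. On $\frac12\overline{\mathcal H}$, Cauchy's inequalities bound every derivative of $g$ by $C\sup|A|$. Therefore
$$\|\mathcal F(A)\|_{\ell+1}\le C_\ell\,(1+\sup|A|)^2\,\|A\|_\ell.\tag{3.7}$$
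Being a polynomial map, $\mathcal F:\mathcal A^\ell\to\mathcal A^{\ell+1}$ is also Lipschitz on bounded sets.

*Step 3: iteration.* By (3.6) and (3.7), the Picard iterates for
$$A(t)=U(t)A_1-\int_0^tU(t-t')\mathcal F(A(t'))\,dt'$$
converge in $C([-\delta,\delta];\mathcal A^{5/2})$ for some $\delta>0$. Since (3.7) is linear in the top norm, they are bounded in every $\mathcal A^\ell$ on the same interval. By interpolation they converge in every $\mathcal A^\ell$. The limit is the required solution. ∎

### 3.3. Proof of Theorem 1.2

*Necessity.* Let $y\in\mathcal B$ be a solution with a smooth control. Extend $u$ smoothly beyond $T$. By Lemma 2.2, $y$ extends to a trajectory on an open interval containing $T$. Differentiating (1.2) in time shows that $y(\cdot,T)$ is compatible. By Proposition 3.1(a), the flat output belongs to $\mathcal Z$. Proposition 2.2 then gives $A(\cdot,T)\in\mathcal A^\infty$. So $y(\cdot,T)\in\mathcal R$.

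*Sufficiency.* Let $y_1\in\mathcal R$, and let $A_1\in\mathcal A^\infty$ be its transform. We first construct a trajectory through $y_1$. Let $\tilde A$ be the solution given by Proposition 3.2. It need not satisfy (2.6), but we show that it does so to infinite order at $t=0$.

By Borel's lemma there is a smooth real function
$$\check y(x,t)=\sum_n\chi(t/\delta_n)\,Y_n(x)\,\frac{t^n}{n!},$$
where $\chi$ is a cutoff equal to one near $0$ and $\delta_n\to0$ fast enough. It satisfies (1.2) because $y_1$ is compatible. It satisfies (1.1) up to an error that vanishes to infinite order at $t=0$.

By Step 3 of the proof of Proposition 2.1, its transform $\check A$ satisfies (2.6), and it satisfies (2.5) up to an error of the same kind. Equation (2.5) determines all time derivatives at $t=0$ from the initial value. Hence $\tilde A-\check A$ vanishes to infinite order at $t=0$ on $[0,1]$.

By Proposition 3.1(b), the function
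$$z^*=\operatorname{Re}\tilde A''(0,\cdot)-q_*^3$$
belongs to $\mathcal Z((-\delta,\delta))$. Let $y^*$ be the trajectory with flat output $z^*$, and let $A^*$ be its transform. Since $\check A$ is real, the Cauchy data of $A^*$ and $\tilde A$ at $x=0$ have the same Taylor series at $t=0$. By (2.5), all derivatives of $A^*$ and $\tilde A$ then agree at $(0,0)$. Both functions are holomorphic in $x$, so $A^*(\cdot,0)=A_1$. Thus $y^*(\cdot,0)=y_1$.

It remains to join $y_0$ to this trajectory. Take $\bar z$ and $\chi_0$ as in Section 2.4. Choose $\chi_1\in G^2$ equal to one near $0$, with compact support in $|t|<\min(\delta,T/2)$. The function
$$z(t)=\chi_0(t)\bar z(t)+(\chi_1z^*)(t-T)$$
belongs to $\mathcal Z((0,\infty))$. Its trajectory $y$ equals the free solution for small $t$, and it equals $y^*(\cdot,t-T)$ for $t$ near $T$. So $u=y(-1,\cdot)\in C^\infty([0,T])$ steers $y_0$ to $y_1$. ∎

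*Proof of Corollary 1.1.* The first assertion holds because $\mathcal R$ depends neither on $y_0$ nor on $T$. For the second, the free solution issued from any $y_0\in L^2$ lies in $\mathcal R$ for small $t>0$, and it tends to $y_0$ as $t\to0$.

The first half of the third assertion holds because $\Phi$ preserves $\mathcal A^\infty$. For the second half, let $A\in\mathcal A^\infty$. Then $\Gamma_x$ is a holomorphic family of compact operators on $\mathcal H$, with $\Gamma_0=0$. By the analytic Fredholm theorem, (2.4) is meromorphic in $\mathcal H$. ∎

## Appendix. Proof of Lemma 2.2

*Well-posedness.* By the linear theory [14], a mild solution of (2.9) on $J=[t_0,t_1]$, with $|J|\le1$, satisfies
$$\|w\|_{\mathcal B(J)}\le C\big(\|w(t_0)\|_{L^2}+\|F'\|_{L^1(J;L^2)}\big).$$
We have $\|g\|_{L^4L^\infty}^2\le C\|g\|_{L^\infty L^2}\|g\|_{L^2H^1}$. If $y$ and $\tilde y$ have $\mathcal B(J)$ norms at most $M$, Hölder's inequality therefore gives
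$$\|(f(y)-f(\tilde y))'\|_{L^1L^2}\le C(1+M)\big(|J|^{1/4}+\|y\|_{L^2H^1}+\|\tilde y\|_{L^2H^1}\big)\|y-\tilde y\|_{\mathcal B(J)}.$$
The factor in the large parentheses is small on short intervals. This gives uniqueness. It also gives local existence, by contraction in a small ball around the linear solution.

Put $\delta_hg=g(\cdot,\cdot+h)-g$. The same estimates, applied on finitely many short intervals, give
$$\|\delta_hy\|_{\mathcal B([t_0,t_1])}\le C\big(\|\delta_hy(t_0)\|_{L^2}+h\big).$$
Below, $J'\Subset J\Subset(0,T)$ are arbitrary intervals, $h>0$ is small, and $\|\cdot\|_J$ is the norm of $L^2((-1,0)\times J)$. Averaging over $t_0$ gives
$$\|\delta_hy\|_{\mathcal B(J')}\le C\big(\|\delta_hy\|_J+h\big).\tag{A.1}$$

*Smoothness.* Apply (2.10) with $\beta=m=1$ to $\delta_h^kw$. Then integrate its equation over $(t,t+h)$, and apply (2.11) with $\ell=h^{1/3}$. We obtain
$$\|\delta_h^kw'\|_{J'}+h^{-1/3}\|\delta_h^{k+1}w\|_{J'}\le C\big(\|\delta_h^kw\|_J+\|\delta_h^kF\|_J\big).\tag{A.2}$$

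The case $k=0$ and (A.1) give $\|\delta_hy\|_{\mathcal B(J)}=O(h^{1/3})$. Since $y\in L^4L^\infty$, it follows that $\|\delta_hF\|_J=O(h^{1/3})$. The case $k=1$ then gives $\|\delta_h^2y\|_J=O(h^{2/3})$. By Marchaud's inequality, the same bound holds for $\delta_hy$. Using (A.1) again, we find $y\in H^\sigma_{\rm loc}(0,T;H^1)$ for all $\sigma<2/3$. In particular $y$ is locally bounded.

Now suppose that $y\in L^2_xH^\sigma_t$ locally. Since $y$ is locally bounded, Moser's product inequality in $t$ gives the same regularity for $F$. Then (A.2), with $k>\sigma$, gives $y\in L^2_xH_t^{\sigma+1/4}$ locally. Iterating, and using the first term of (A.2), we get $y\in C^\infty((0,T);H^1)$. The equation $y'''=-\partial_ty-f(y)'$ then gives smoothness in $x$ up to the boundary. ∎
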